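\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Co-spectral radius along random free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

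\begin{abstract}
We prove that every countable non-amenable group has a random free subgroup, realized inside the orbits of its Bernoulli shift, along which unitary representations behave like those of a simple Lie group. Every representation without invariant vectors becomes mixing, and matrix coefficients decay exponentially at a rate proportional to the spectral gap. This strengthens the Gaboriau--Lyons theorem. As an application, we solve the measurable von Neumann problem relative to a subgroup: $H$ fails to be co-amenable exactly when some random free subgroup meets each conjugate of $H$ in a finite set.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a countable group $\Gamma$ and a symmetric probability measure $\mu$ whose support generates it. For a unitary representation $(\pi,\cH)$ put
\[ \pi(\mu):=\sum_{g\in\Gamma}\mu(g)\pi(g),\qquad \gap(\pi):=\inf\operatorname{spec}\big(I-\pi(\mu)\big).\]
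The \textbf{co-spectral radius} $\rho(\Gamma/H)$ of a subgroup $H$ is the norm of $\pi(\mu)$ for $\pi=\ell^2(\Gamma/H)$. The subgroup is \textbf{co-amenable} if $\rho(\Gamma/H)=1$.

Co-amenable subgroups have large intersections. Fraczyk and van Limbeek \cite{FvL} showed that intersecting an invariant random subgroup with a co-amenable subgroup does not change its co-spectral radius. We are interested in the opposite direction. If $H$ is not co-amenable, is there a free subgroup that avoids $H$ and its conjugates? For $H=\{e\}$ this is von Neumann's problem, whose answer is negative. For general $H$ the answer is negative even when $\Gamma$ is free (Example \ref{ex:Burnside}).

Von Neumann's problem does have a positive answer in measured group theory. Let $(X_\Gamma,\nu)$ be the Bernoulli shift $[0,1]^\Gamma$. A \textbf{random copy} of a countable group $\Lambda$ in $\Gamma$ is an essentially free action of $\Lambda$ on $X_\Gamma$ whose orbits lie in $\Gamma$-orbits. We denote it by its cocycle $c$, defined by $w\cdot x=c(w,x)x$. For almost every $x$, the map $w\mapsto c(w,x)$ is an injection of $\Lambda$ into $\Gamma$. A \textbf{random free subgroup} is a random copy of the free group $F_2=\langle\alpha,\beta\rangle$. This is a special case of Monod's notion of a random subgroup \cite{Monod}.

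\begin{thm}[Gaboriau--Lyons \cite{GL}]\label{thm:GL}
Every countable non-amenable group has an ergodic random free subgroup.
\end{thm}

A representation $(\pi,\cH)$ of $\Gamma$ can be restricted to a random copy of $\Lambda$. The result is the representation $\pi^c$ of $\Lambda$ on $L^2(X_\Gamma;\cH)$ given by
\[ (\pi^c(w)\xi)(w\cdot x):=\pi(c(w,x))\,\xi(x).\]
We write $\kappa^c$ for the Koopman representation of $\Lambda$ on $L^2_0(X_\Gamma)$. A representation is \textbf{mixing} if its matrix coefficients vanish at infinity, and \textbf{subregular} if it embeds in a multiple of the regular representation. A representation $\sigma$ of a free group \textbf{decays at rate $b$} if
\[|\langle\sigma(w)\xi,\eta\rangle|\leq C_{\xi,\eta}\,e^{-b|w|}\]
for all $w$ and all $\xi,\eta$ in some dense subspace.

Theorem \ref{thm:GL} gives no control on $\pi^c$. We show that one random free subgroup can control all representations of $\Gamma$ at once.

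\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable non-amenable group and let $K\geq1$. There is a random free subgroup $c$ of $\Gamma$ such that the following holds for every unitary representation $\pi$ of $\Gamma$.
\begin{enumerate}
\item If $\pi$ has no nonzero invariant vectors, then $\pi^c$ is mixing.
\item The representation $\pi^c$ decays at rate $K\gap(\pi)$, and for every $w\in F_2$,
\[ \Big\|\int \pi(c(w,x))\,d\nu(x)\Big\|\leq e^{-K\gap(\pi)|w|}.\]
\item The Koopman representation $\kappa^c$ decays at rate $K$.
\end{enumerate}
In particular $\kappa^c$ is subregular, and so is $\pi^c$ whenever $K\gap(\pi)>\frac12\log3$.
\end{thm}

Part (1) is an analogue of the Howe--Moore theorem \cite{HM}, and part (2) is an analogue of the $L^p$ estimates for simple Lie groups \cite{Cowling}. Here they hold for an arbitrary non-amenable group. Applying the theorem to $\ell^2(\Gamma/H)$, we can describe co-amenability by intersections alone. We write $H^g:=g^{-1}Hg$.

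\begin{cor}\label{cor:coamenable}
Let $\Gamma$ be non-amenable and let $H$ be a subgroup. Then $H$ is not co-amenable if and only if there is a random free subgroup $c$ such that
\[ \{w\in F_2\mid c(w,x)\in H^g\}\]
is almost surely finite for every $g\in\Gamma$. For $c$ as in Theorem \ref{thm:main}, all $H$ and all $g$,
\begin{equation}\label{eq:return}
\nu\{x\mid c(w,x)\in H^g\}\leq e^{-K(1-\rho(\Gamma/H))|w|}.
\end{equation}
\end{cor}

\begin{rmk}
The conjugates cannot be left out (Example \ref{ex:wreath}). The estimate \eqref{eq:return} also holds for the co-spectral radius of subrelations studied by Ab\'ert, Fraczyk and Hayes \cite{AFH,Hayes}; see Remark \ref{rmk:subrelations}.
\end{rmk}

Koopman representations give a statement about measure-preserving actions.

\begin{cor}\label{cor:actions}
Let $\Gamma$ be non-amenable and let $\Gamma\curvearrowright Z$ be an ergodic probability measure preserving action. Then the orbits of $\Gamma$ on $X_\Gamma\times Z$ contain the orbits of a free mixing action of $F_2$. If $\Gamma\curvearrowright Z$ has spectral gap, this action can be chosen with subregular Koopman representation. Its Schreier graphing is then Ramanujan: the Markov operator has norm at most $\sqrt3/2$ on $L^2_0(X_\Gamma\times Z)$.
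\end{cor}

Finally, we obtain a characterization of property (T).

\begin{cor}\label{cor:T}
A non-amenable group has property (T) if and only if it has a random free subgroup $c$ such that $\pi^c$ is subregular for every $\pi$ without nonzero invariant vectors.
\end{cor}

Theorem \ref{thm:GL} has been extended in other directions: to Bernoulli extensions of equivalence relations by Bowen, Hoff and Ioana \cite{BHI}, to all Bernoulli shifts by Bowen \cite{Bowen}, and to bounded cocycles by Kun \cite{Kun}. These results do not address the representations $\pi^c$, and Theorem \ref{thm:main} does not contain them. In particular our cocycle need not be bounded. We do not use Theorem \ref{thm:GL}, so we also get a proof of it that needs neither cost nor indistinguishability of clusters.

\subsection{Outline of the proof}
Label the edges of the Cayley tree of $F_2$ by independent $\mu$-random elements and multiply along geodesics. The value at $w$ has law $\mu^{*|w|}$, which gives a bound like the one in (2). However, this map is not injective and does not come from a partition of $\Gamma$-orbits. We have to imitate it with bijections. We also have to keep the independence exact: when $\pi$ factors through a finite quotient, the decay comes only from cancellation and cannot be seen by counting paths.

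We first build a forest in the orbits of $X_\Gamma$. One part of it is a graph $\Psi$ whose Laplacian with coefficients in $\pi$ is bounded below by a constant times $\gap(\pi)$, for all $\pi$ simultaneously. The rest consists of the orbits of two transformations $h_1,h_2$. As in \cite{GL}, the forest comes from percolation on a generating set with small spectral radius, an idea of Pak and Smirnova-Nagnibeda \cite{PSN}. The lower bound uses that a free group acts with spectral gap on any independent Bernoulli factor. This is a form of Popa's spectral gap principle \cite{Popa}, which Chifan and Ioana \cite{CI} applied to subrelations of Bernoulli shifts.

We then take a random matching $t$ in $\Psi$ and put $\alpha=h_1th_1$, $\beta=h_2th_2$. A reduced word never applies $t$ twice in the same component of $\Psi$. Its random choices are therefore independent, and matrix coefficients factor into products of contractions. This proves (2) and (3).

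That argument gives no estimate when $\gap(\pi)=0$. To obtain (1), we pass to a further random subgroup whose construction is invariant under all automorphisms of a regular tree. Its matrix coefficients are governed by the non-backtracking walk, as in the Howe--Moore theorem for trees \cite{LM}.

\subsection*{Outline of the paper}
Section \ref{sec:background} collects the facts we need on representations, random subgroups and percolation. The forest is built in Section \ref{sec:forest}. We prove exponential decay in Section \ref{sec:decay} and mixing for free groups in Section \ref{sec:mixing}. Section \ref{sec:proof} combines the two and derives the corollaries.

\section{Background}\label{sec:background}

Hilbert spaces are separable, and null sets are ignored. We write $A\lesssim B$ if $A\leq CB$ for an absolute constant $C$.

\subsection{Representations}
Let $\lambda$ denote the regular representation. For a symmetric probability measure $\theta$ put
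\[\cE_\theta(v):=\langle (I-\pi(\theta))v,v\rangle=\tfrac12\sum_g\theta(g)\|\pi(g)v-v\|^2 .\]
Since $\mu$ generates $\Gamma$, we have $\cE_\mu(v)=0$ only for invariant $v$, and $\gap(\pi)=0$ exactly when $\pi$ has almost invariant vectors. Always $\gap(\pi)\leq2$. For $\pi=\ell^2(\Gamma/H)$ we have $\gap(\pi)=1-\rho(\Gamma/H)$. By Kesten's theorem \cite{Kesten}, $\|\lambda(\mu)\|<1$ if $\Gamma$ is non-amenable, and simple random walk on the $d$-regular tree has norm $2\sqrt{d-1}/d$.

We use three standard facts.
\begin{itemize}
\item Subregular representations are mixing, and their tensor products with arbitrary representations are subregular.
\item The representation of $\Gamma$ on $L^2_0(X_\Gamma)$ is subregular \cite[Thm 2.1]{LN}.
\item If $\langle\pi(\cdot)\xi,\xi\rangle$ is square-summable for a dense set of $\xi$, then $\pi$ is subregular \cite[13.8.6]{Dixmier}.
\end{itemize}
By the last fact, a representation of $F_2$ that decays at a rate $b>\frac12\log3$ is subregular.

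\subsection{Random subgroups}
The shift is $(gx)(h)=x(g^{-1}h)$, and the \textbf{label} of a point $x$ is $x(e)$. As a $\Gamma$-space, $X_\Gamma$ is isomorphic to any finite power of itself.

Let $\Gamma\curvearrowright X$ be a free probability measure preserving action. A measurable bijection of the form $\varphi(x)=c(\varphi,x)x$ acts unitarily on $L^2(X;\cH)$ by
\[(\hat\pi(\varphi)\xi)(\varphi x):=\pi(c(\varphi,x))\xi(x).\]
It lifts to any product $X\times X'$ of $\Gamma$-spaces by $(x,x')\mapsto c(\varphi,x)(x,x')$. For $g\in\Gamma$ we set
\[\nabla\xi(x,gx):=\xi(gx)-\pi(g)\xi(x).\]
The norm of $\nabla\xi(x,y)$ is symmetric in $x$ and $y$. We identify $\cH$ with the constant functions in $L^2(X;\cH)$.

\begin{lem}\label{lem:absorb}
Let $Y\subset X$ have positive measure, and let $\Lambda$ act freely on $Y$ with orbits inside $\Gamma$-orbits. For every $\pi$, the representation of $\Lambda$ on
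\[L^2(Y\times X_\Gamma;\cH)\ominus L^2(Y;\cH)\]
is subregular.
\end{lem}
\begin{proof}
This space is $L^2(Y;L^2_0(X_\Gamma)\otimes\cH)$, and $L^2_0(X_\Gamma)\otimes\cH$ is a subregular representation of $\Gamma$. So it suffices to treat $L^2(Y;\ell^2(\Gamma))$, which comes from the action $w(y,g)=(wy,c(w,y)g)$ on $Y\times\Gamma$. Each set $Y\times\{g\}$ is disjoint from its nontrivial translates, and these sets cover $Y\times\Gamma$. Hence the action has a measurable fundamental domain.
\end{proof}

\begin{lem}\label{lem:inherit}
If $\pi$ is mixing, then $\pi^c$ is mixing for every random copy $c$.
\end{lem}
\begin{proof}
For bounded functions $f,f'$ and $v,v'\in\cH$ we have
\[|\langle\pi^c(w)(f\otimes v),f'\otimes v'\rangle|\leq\|f\|_\infty\|f'\|_\infty\int|\langle\pi(c(w,x))v,v'\rangle|\,d\nu(x).\]
By injectivity, $\sum_w\nu\{x\mid c(w,x)\in E\}\leq|E|$ for finite $E\subset\Gamma$. Thus $c(w,\cdot)\to\infty$ in measure as $w\to\infty$, and the integral tends to $0$.
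\end{proof}

Random copies can be composed.

\begin{lem}\label{lem:compose}
Let $c$ be a random copy of $\Lambda$ in $\Gamma$, and let $c'$ be a random copy of $\Lambda'$ in $\Lambda$. There is a random copy $c''$ of $\Lambda'$ in $\Gamma$ such that for every $\pi$,
\[\pi^{c''}\cong(\pi^c\oplus\tau)^{c'}\qquad\text{and}\qquad \kappa^{c''}\cong(\kappa^c\oplus\tau_0)^{c'}\oplus\kappa^{c'},\]
where $\tau$ and $\tau_0$ are subregular representations of $\Lambda$. The first isomorphism takes constant functions to constant functions.
\end{lem}
\begin{proof}
Lift the action of $\Lambda$ from the first factor to $X_\Gamma\times X_\Gamma\cong X_\Gamma$. For $p=(x,x')$, define $b(p)\in X_\Lambda$ by letting $b(p)(w)$ be the label of the second coordinate of $w^{-1}p$. The map $b$ is $\Lambda$-equivariant. Given $x$, it reads distinct coordinates of $x'$. Let $z(p)$ consist of $x$ and the remaining coordinates of $x'$. Then $z$ defines a $\Lambda$-factor $Z$, the maps $z$ and $b$ are independent, and together they determine $p$. So $X_\Gamma\times X_\Gamma\cong Z\times X_\Lambda$ as $\Lambda$-spaces.

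Let $w\in\Lambda'$ act by $p\mapsto c'(w,b(p))\cdot p$. This action is free, and its orbits lie in $\Gamma$-orbits. Its representation on
\[L^2(Z\times X_\Lambda;\cH)=L^2(X_\Lambda;L^2(Z;\cH))\]
is $\Sigma^{c'}$, where $\Sigma$ is the representation of $\Lambda$ on $L^2(Z;\cH)$. By Lemma \ref{lem:absorb}, $\Sigma=\pi^c\oplus\tau$ with $\tau$ subregular. Taking $\pi$ trivial and removing the constants gives the second isomorphism.
\end{proof}

\subsection{Percolation}
Let $\theta$ be a symmetric probability measure on $\Gamma$ and put $r:=\|\lambda(\theta)\|$. In \textbf{$\theta$-percolation of intensity $m$}, each unordered pair $\{y,gy\}$ with $g\neq e$ in a free orbit is joined by a Poisson number of edges with mean $m\theta(g)$, independently of the other pairs. It can be defined on the orbits of $X_\Gamma$, by letting each $y$ use its label to send a Poisson number of edges with mean $m\theta(g)/2$ to $gy$. Two parallel edges count as a cycle.

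We have $\theta^{*k}(g)\leq r^k$. If $mr\leq\frac12$, a union bound over self-avoiding paths gives
\begin{equation}\label{eq:twopoint}
\bbP(x\text{ is connected to }gx)\leq\sum_{k\geq1}m^k\theta^{*k}(g)\leq2mr\qquad(g\neq e).
\end{equation}
We also use the \textbf{Mecke formula} \cite[Thm 4.1]{LP}. For an event $A$, the expected number of edges between $x$ and $gx$ whose removal leaves a configuration in $A$ equals $m\theta(g)\bbP(A)$.

\section{A forest that detects the spectral gap}\label{sec:forest}

From now on $\Gamma$ is non-amenable and $\eps:=1/100$.

\subsection{A Poincar\'e inequality}
The first lemma says that a few edges can be deleted from the Bernoulli shift without losing the spectral gap of any representation. Call $\cG\subset X_\Gamma\times\Gamma$ \textbf{symmetric} if it is invariant under $(x,g)\mapsto(gx,g^{-1})$.

\begin{lem}\label{lem:poincare}
Let $\theta$ be a symmetric probability measure with $\|\lambda(\theta)\|\leq\eps$. Let $Y\subset X_\Gamma$ have positive measure, and let $\cG$ be a symmetric measurable set of pairs $(x,g)$ with $x,gx\in Y$. Assume that
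\begin{enumerate}
\item $\theta\{g\mid(x,g)\notin\cG\}\leq\eps$ for every $x\in Y$, and
\item $\nu\{x\in X_\Gamma\mid(x,g)\notin\cG\}\leq\eps$ for every $g\in\supp\theta\setminus\{e\}$.
\end{enumerate}
Let $\pi$ be any representation, let $\xi\in L^2(X_\Gamma;\cH)$, and let $v$ be the mean of $\xi$ over $Y$. Then
\[\int\sum_{g:\,(x,g)\in\cG}\theta(g)\|\nabla\xi(x,gx)\|^2\,d\nu(x)\geq\|(\xi-v)\one_Y\|^2+\cE_\theta(v).\]
\end{lem}
\begin{proof}
Put $u:=(\xi-v)\one_Y$. Then $u$ has mean zero, and the left-hand side does not change if we replace $\xi$ by $u+v$. The representation of $\Gamma$ on $L^2(X_\Gamma;\cH)$ is the sum of $\pi$ and the subregular representation on $L^2_0(X_\Gamma)\otimes\cH$. Summing over all pairs, we therefore get
\[\int\sum_{g\in\Gamma}\theta(g)\|\nabla(u+v)(x,gx)\|^2\,d\nu\geq2(1-\eps)\|u\|^2+2\cE_\theta(v).\]
It remains to bound the contribution of the pairs outside $\cG$. We have
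\[\|\nabla(u+v)(x,gx)\|^2\leq4\|u(x)\|^2+4\|u(gx)\|^2+2\|\pi(g)v-v\|^2.\]
The function $u$ is supported on $Y$, so by symmetry and (1) the first two terms contribute at most $8\eps\|u\|^2$. By (2), the last term contributes at most $4\eps\cE_\theta(v)$. This leaves at least $(2-10\eps)\|u\|^2+(2-4\eps)\cE_\theta(v)$.
\end{proof}

\subsection{Construction of a core}
Let $\theta$ be the $n$-th convolution power of $\frac12(\delta_e+\mu)$. Then $r:=\|\lambda(\theta)\|\to0$ as $n\to\infty$. Since $1-s^n\geq1-s$ on $[0,1]$, in every representation
\begin{equation}\label{eq:compare}
\cE_\theta(v)\geq\tfrac12\cE_\mu(v).
\end{equation}

Write $X_\Gamma\cong X:=X_0\times X_1\times X_2$, where each factor is a copy of $X_\Gamma$. Use the labels of $X_0$ to define six independent $\theta$-percolations $\omega_1,\dots,\omega_6$ of intensity $m$, and let $\omega$ be their union. Use the labels of $X_1$ to define a $\theta$-percolation $\omega'$ of intensity $1/8$. The factor $X_2$ is reserved for Section \ref{sec:decay}.

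Let $\Phi_i$ be the set of edges of $\omega_i$ that lie on no cycle of $\omega$. The union of the $\Phi_i$ is a forest. Call a pair $(x,g)\in X_0\times\Gamma$ \textbf{good} if $g=e$, or if the conditional probability, given $x$, that $\omega\cup\omega'$ connects $x$ to $gx$ is at most $\frac12$. The set of good pairs is symmetric.

\begin{lem}\label{lem:core}
For suitable $m$ and $n$ there is a set $Y\subset X_0$ with $\nu(Y)\geq\frac12$ such that
\begin{enumerate}
\item every point of $Y$ lies in an infinite component of each $\Phi_i$, and
\item $\theta$, $Y$ and $\cG:=\{(x,g)\text{ good}\mid x,gx\in Y\}$ satisfy the hypotheses of Lemma \ref{lem:poincare}.
\end{enumerate}
\end{lem}
\begin{proof}
Put $M:=6m+1$ and $\delta:=2Mr$, and assume $\delta\leq\eps/4$. In particular $r\leq\eps/8$. By \eqref{eq:twopoint} and Markov's inequality, for each $g$ the set of $x$ for which $(x,g)$ is not good has measure at most $2\delta$. By \eqref{eq:twopoint} and the Mecke formula, the expected number of $\omega$-edges at $x$ that lie on a cycle of $\omega$ is at most $M\delta$.

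Let $N_i$ be the union of the finite components of $\Phi_i$. These are trees, so by the mass transport principle the average $\Phi_i$-degree on $N_i$ is at most $2$. Hence at least half of $N_i$ has $\Phi_i$-degree at most $3$. The $\omega_i$-degree is Poisson with mean $m(1-\theta(e))\geq m/2$. If $p_m$ is the probability that a Poisson variable of mean $m/2$ is at most $3$, we get $\nu(N_i)\leq2p_m+2M\delta$. Set
\[D_0:=\bigcup_{i=1}^6N_i\;\cup\;\big\{x\mid\theta\{g\mid(x,g)\text{ is not good}\}>\eps/2\big\}.\]
Then $\nu(D_0)\leq12p_m+12M\delta+4\delta/\eps$. Choose $m$, and then $n$, so large that $\delta\leq\eps/4$ and $\nu(D_0)\leq\eps/8$.

Next we prune, in the manner of \cite{BLS}. Let $Pf(x):=\sum_g\theta(g)f(gx)$ and define an increasing sequence of sets by
\[D_{j+1}:=D_0\cup\{P\one_{D_j}>\eps/2\}.\]
Suppose $\nu(D_j)\leq\eps/4$. The operator $P$ has norm at most $r$ on $L^2_0(X_0)$, so Chebyshev's inequality gives
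\[\nu\{P\one_{D_j}>\eps/2\}\leq\nu\{P\one_{D_j}-\nu(D_j)>\eps/4\}\leq\frac{16r^2}{\eps^2}\,\nu(D_j)\leq\frac\eps8.\]
Thus $\nu(D_{j+1})\leq\eps/4$. By induction, $D:=\bigcup_jD_j$ has measure at most $\eps/4$.

Put $Y:=X_0\setminus D$. On $Y$ we have $P\one_D\leq\eps/2$, which together with the definition of $D_0$ gives condition (1) of Lemma \ref{lem:poincare}. Condition (2) holds because $2\delta+2\nu(D)\leq\eps$.
\end{proof}

\subsection{Construction of the forest}
Keep the notation $D=X_0\setminus Y$. Since $\Gamma$ acts ergodically and $\nu(D)\leq\nu(Y)$, there is a measurable injection $\psi\colon D\to Y$ with $\psi(z)\in\Gamma z$.

Let $R_i$ be the relation of lying in the same component of $\Phi_i$. By Lemma \ref{lem:core} and Poincar\'e recurrence, its restriction to any measurable subset of $Y$ has infinite classes. A countable Borel equivalence relation with infinite classes contains the orbit relation of an aperiodic Borel automorphism \cite[Lemma 3.25]{JKL}. So we can choose aperiodic automorphisms $a_1,\dots,a_4$ of $Y$ and $a_5,a_6$ of $\psi(D)$ such that $a_i$ moves points inside their $R_i$-classes. Define automorphisms of $X_0$ by
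\[h_1:=\begin{cases}a_3&\text{on }Y,\\ \psi^{-1}a_5\psi&\text{on }D,\end{cases}\qquad\qquad h_2:=\begin{cases}a_4&\text{on }Y,\\ \psi^{-1}a_6\psi&\text{on }D.\end{cases}\]
We lift all these sets and maps to $X$ and keep their names.

Call an edge of $\omega'$ \textbf{retained} if its endpoints lie in $Y$, it is the only edge of $\omega'$ at either endpoint, and it lies on no cycle of $\omega\cup\omega'$. The retained edges form a matching. Let $\iota$ be the involution that swaps matched points and fixes all others. For $(x_0,g)\in\cG$ with $g\neq e$, the Mecke formula gives
\begin{equation}\label{eq:sprinkle}
\bbP(\iota x=gx\mid x_0)\geq\frac{\theta(g)}8\Big(1-\frac28-\frac12\Big)=\frac{\theta(g)}{32}.
\end{equation}

Let $\Psi$ be the graph on $X$ formed by the retained edges, the edges $\{y,a_1y\}$ and $\{y,a_2y\}$ for $y\in Y$, and the edges $\{z,\psi z\}$ for $z\in D$. Its degrees are at most $6$. Its \textbf{Laplacian} on $L^2(X;\cH)$ is
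\[\Delta\xi(x):=\sum_{y\sim x}\nabla\xi(y,x),\qquad\text{so that}\qquad\langle\Delta\xi,\xi\rangle=\frac12\int\sum_{y\sim x}\|\nabla\xi(x,y)\|^2\,d\nu(x).\]
We have $0\leq\Delta\leq12$.

\begin{prop}\label{prop:forest}
The graph $\Psi$ has the following properties.
\begin{enumerate}
\item The multigraph obtained by adding the edges $\{x,h_1x\}$ and $\{x,h_2x\}$, $x\in X$, to $\Psi$ is a forest.
\item For every $\pi$ and $\xi$ we have $\gap(\pi)\|\xi\|^2\lesssim\langle\Delta\xi,\xi\rangle$. If $\pi$ has no nonzero invariant vectors, then $\Delta$ is injective.
\item For trivial $\pi$ and $\xi\in L^2_0(X)$ we have $\|\xi\|^2\lesssim\langle\Delta\xi,\xi\rangle$.
\end{enumerate}
\end{prop}
\begin{proof}
We start with (1). Consider the multigraph on $Y$ with edges $\{y,a_iy\}$, $1\leq i\leq6$. A cycle in it splits into maximal runs of edges with the same index $i$. By aperiodicity, each run joins two distinct points of a tree of $\Phi_i$. Replacing each run by the geodesic in that tree gives a closed non-backtracking path in the forest $\bigcup_i\Phi_i$, which is impossible.

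Now add the retained edges. The endpoints of each edge $\{y,a_iy\}$ are connected in $\omega$, so a cycle through a retained edge would put that edge on a cycle of $\omega\cup\omega'$. We therefore still have a forest. The multigraph in (1) is obtained from it by splitting each $y\in\psi(D)$ into the adjacent vertices $y$ and $\psi^{-1}y$, and attaching the edges of index $5$ and $6$ to the latter. This creates no cycles.

For (2) and (3), put $Q:=\langle\Delta\xi,\xi\rangle$. Write $\xi=\eta+\zeta$, where $\eta:=\bbE[\xi\mid x_0]$. By (1), the maps $a_1,a_2$ generate a free action of $F_2$ on $Y$. It is lifted from $X_0$, so it preserves this orthogonal decomposition. Lemma \ref{lem:absorb} and Kesten's theorem give
\begin{equation}\label{eq:zeta}
(4-2\sqrt3)\|\zeta\one_Y\|^2\leq\sum_{i=1}^2\int_Y\|\nabla\zeta(y,a_iy)\|^2\leq\sum_{i=1}^2\int_Y\|\nabla\xi(y,a_iy)\|^2\leq Q.
\end{equation}
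The involution $\iota$ moves only points of $Y$, and it moves them along edges of $\Psi$. Hence
\[\|\hat\pi(\iota)\eta-\eta\|\leq\|\hat\pi(\iota)\xi-\xi\|+2\|\zeta\one_Y\|\lesssim\sqrt Q.\]
Since $\eta$ depends only on $x_0$, we can bound the left-hand side from below using \eqref{eq:sprinkle}:
\[\|\hat\pi(\iota)\eta-\eta\|^2\geq\frac1{32}\int\sum_{g:\,(x_0,g)\in\cG}\theta(g)\|\nabla\eta(x_0,gx_0)\|^2\,d\nu(x_0).\]
Let $v$ be the mean of $\eta$ over $Y$. Combining Lemma \ref{lem:poincare} with \eqref{eq:compare} and \eqref{eq:zeta}, we obtain
\begin{equation}\label{eq:key}
\|(\xi-v)\one_Y\|^2+\cE_\mu(v)\lesssim Q.
\end{equation}
Finally, the edges $\{z,\psi z\}$ give
\begin{equation}\label{eq:pendant}
\|\xi\one_D\|^2\leq2Q+2\|\xi\one_Y\|^2.
\end{equation}

These two inequalities show that $\|\xi\|^2\lesssim Q+\|v\|^2$ and $\cE_\mu(v)\lesssim Q$. Both claims in (2) follow, because $\gap(\pi)\|v\|^2\leq\cE_\mu(v)$ and $\gap(\pi)\leq2$.

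If $\pi$ is trivial, subtracting $v$ from $\xi$ does not change $Q$. Applying \eqref{eq:pendant} to $\xi-v$ and using \eqref{eq:key}, we get $\|\xi-v\|^2\lesssim Q$. For $\xi$ of mean zero, $\|\xi\|\leq\|\xi-v\|$, which proves (3).
\end{proof}

\section{Exponential decay of matrix coefficients}\label{sec:decay}

In this section we prove parts (2) and (3) of Theorem \ref{thm:main} with a small constant in place of $K$, together with a weak form of part (1).

\begin{prop}\label{prop:decay}
There is an absolute constant $0<a\leq\frac12$ such that every non-amenable $\Gamma$ has a random free subgroup $c$ with the following properties.
\begin{enumerate}
\item For every $\pi$, the representation $\pi^c$ decays at rate $a\gap(\pi)$. For constant functions $v,v'\in\cH$,
\[|\langle\pi^c(w)v,v'\rangle|\leq e^{-a\gap(\pi)|w|}\|v\|\|v'\|.\]
\item The representation $\kappa^c$ decays at rate $a$.
\item If $\pi$ has no nonzero invariant vectors, then $\pi^c(\alpha)^n\to0$ weakly.
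\end{enumerate}
\end{prop}

\subsection{The generators}
We keep the notation of Section \ref{sec:forest}. In this section, labels are those of $X_2$. Given $(x_0,x_1)$, the labels of the points of $\Gamma x$ are independent and uniform, and together they determine $x_2$.

Order the $\Psi$-neighbors of each point measurably in terms of $(x_0,x_1)$. Each point uses its label to choose at most one neighbor, every neighbor being chosen with probability $1/12$. Let $t$ be the involution that swaps two points if they choose each other and fixes all other points. Given $(x_0,x_1)$, we have $tx=y$ with probability $1/144$ for each neighbor $y$ of $x$. The corresponding averaging operator on $L^2(X;\cH)$ is
\[T:=I-\Delta/144,\qquad0\leq T\leq I.\]
By Proposition \ref{prop:forest}, for an absolute $0<a\leq\frac12$ we have
\begin{equation}\label{eq:Tnorm}
\|T\|\leq e^{-a\gap(\pi)},\qquad\text{and}\qquad\|T|_{L^2_0(X)}\|\leq e^{-a}\text{ for trivial }\pi.
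\end{equation}

Let $F_2$ act on $X$ by
\[\alpha:=h_1th_1,\qquad\beta:=h_2th_2.\]
Each letter $s\in\{\alpha^{\pm1},\beta^{\pm1}\}$ acts as $h_sth_s$, where $h_{\alpha^{\pm1}}:=h_1^{\pm1}$ and $h_{\beta^{\pm1}}:=h_2^{\pm1}$. Put
\[V_s:=\hat\pi(h_s)\,T\,\hat\pi(h_s).\]

We call the components of $\Psi$ \textbf{cells}. Take the component of $x$ in the forest of Proposition \ref{prop:forest}(1) and contract each cell to a vertex. The result is a tree $\cT(x)$. The map $t$ preserves cells, and $tx$ depends only on $(x_0,x_1)$ and the labels in the cell of $x$.

Apply a reduced word $w=s_n\cdots s_1$ to $x$. In $\cT(x)$ this traces a path that crosses edges of the types
\[h_{s_1},\,h_{s_1},\,h_{s_2},\,h_{s_2},\,\dots,\,h_{s_n},\,h_{s_n}.\]
No type is followed by its inverse, so the path does not backtrack. The cells of $x$ and $wx$ are therefore at distance $2n$. In particular the action is free. Let $c$ be its cocycle.

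\subsection{Independence along reduced words}
For a letter $s$, deleting the edge $\{x,h_sx\}$ cuts $\cT(x)$ in two. Let $B(x,s)$ be the union of the cells on the side of $h_sx$. The four sets $B(x,s)$ are pairwise disjoint. Like the cells and the tree, they are determined by $(x_0,x_1)$, when viewed as subsets of $\Gamma$ via $g\mapsto gx$.

Let $\cA$ be the $\sigma$-algebra generated by $(x_0,x_1)$ and the labels of the points of $\Gamma x$ that lie in no cell of $\cT(x)$. Let $E$ be the conditional expectation onto $\cA$. We define two subspaces of $L^2(X;\cH)$:
\begin{itemize}
\item $\cK_s$ consists of the functions that depend only on $\cA$ and the labels in $B(x,s)$;
\item $\cK^s$ consists of the functions that depend only on $\cA$ and the labels outside $B(x,s)$.
\end{itemize}

\begin{lem}\label{lem:pingpong}
Let $s$ be a letter.
\begin{enumerate}
\item If $s'\neq s$, then $\cK_{s'}\subset\cK^s$.
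\item If $\zeta\in\cK_s$ and $\zeta'\in\cK^s$, then $\langle\zeta,\zeta'\rangle=\langle E\zeta,E\zeta'\rangle$.
\item If $\zeta\in\cK^s$, then $\pi^c(s)\zeta\in\cK_{s^{-1}}$ and $E\pi^c(s)\zeta=V_sE\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because the sets $B(x,s)$ are disjoint. Part (2) is conditional independence given $\cA$.

For (3), fix a point $y$. Put $q:=h_s^{-1}y$ and let $C\subset B(y,s^{-1})$ be the cell of $q$. For $p\in C$, write $x_p:=h_s^{-1}p$ and define $g_p\in\Gamma$ by $y=g_px_p$. Then
\[(\pi^c(s)\zeta)(y)=\sum_{p\in C}\one_{\{tq=p\}}\,\pi(g_p)\,\zeta(x_p).\]
Given $\cA$, the event $\{tq=p\}$ depends only on the labels in $C$. The value $\zeta(x_p)$ depends only on the labels in the branch of $\cT(y)$ that is attached to $C$ by the edge $\{p,h_s^{-1}p\}$. This edge differs from $\{q,h_sq\}$, so the branch lies in $B(y,s^{-1})\setminus C$. Hence $\pi^c(s)\zeta\in\cK_{s^{-1}}$, and the two random factors in each summand are independent given $\cA$.

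The points $y$ and $x_p$ have the same tree, so conditioning on $\cA$ at $y$ is the same as conditioning on $\cA$ at $x_p$. It follows that
\[(E\pi^c(s)\zeta)(y)=\sum_{p\in C}\bbP(tq=p\mid\cA)\,\pi(g_p)\,(E\zeta)(x_p)=(V_sE\zeta)(y).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
For $k\geq1$, let $\cD_k$ be the space of functions that depend only on $\cA$ and the labels in the cells at distance less than $2k$ from the cell of $x$ in $\cT(x)$. By martingale convergence, $\bigcup_k\cD_k$ is dense in $L^2(X;\cH)$.

Let $\xi\in\cD_k$ and let $w'=s_k\cdots s_1$ be reduced. We claim that $\pi^c(w')\xi\in\cK_{s_k^{-1}}$. Indeed, the path from $y$ to $w'^{-1}y$ enters $B(y,s_k^{-1})$ at its first step and goes to depth $2k$. The labels that determine this path, and the labels that $\xi$ reads at its endpoint, therefore all lie in $B(y,s_k^{-1})$.

Now let $\xi,\eta\in\cD_k$ and $|w|\geq2k$. Write $w$ in reduced form as $w''^{-1}u_j\cdots u_1w'$, where $|w'|=|w''|=k$ and the $u_i$ are letters. Apply parts (1) and (3) of Lemma \ref{lem:pingpong} to the letters $u_1,\dots,u_j$ in turn, and then apply parts (1) and (2). This gives
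\begin{equation}\label{eq:product}
\langle\pi^c(w)\xi,\eta\rangle=\big\langle V_{u_j}\cdots V_{u_1}E\pi^c(w')\xi,\;E\pi^c(w'')\eta\big\rangle.
\end{equation}
Constant functions lie in every $\cK_s$, so for them \eqref{eq:product} holds with $k=0$. Since $\|V_s\|=\|T\|$, part (1) follows from \eqref{eq:Tnorm}. For trivial $\pi$, all operators in \eqref{eq:product} preserve $L^2_0(X)$, and we get (2).

For (3), apply \eqref{eq:product} to $w=\alpha^n$. It then suffices to show that $f_n:=V_\alpha^nf\to0$ weakly for every $f$. With $U:=\hat\pi(h_1)$ we have
\[\|f_n\|^2-\|f_{n+1}\|^2=\langle(I-T^2)Uf_n,Uf_n\rangle\geq\tfrac1{144}\langle\Delta Uf_n,Uf_n\rangle.\]
The left-hand side tends to $0$, so $\Delta Uf_n\to0$. Every weak limit point $f_\infty$ thus satisfies $\Delta Uf_\infty=0$, and $f_\infty=0$ by Proposition \ref{prop:forest}(2).
\end{proof}

\section{Mixing in free groups}\label{sec:mixing}

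Let $d:=40000$, so that $2\sqrt{d-1}/d\leq\eps$. Let $L$ be the free group of rank $d/2$. Let $S$ be its standard symmetric generating set, and in this section let $\theta$ be the uniform measure on $S$. Let $W$ be the free product of $d-2$ groups of order two, with generators $s_1,\dots,s_{d-2}$. Spectral gaps for $L$ and $W$ refer to the uniform measures on these generating sets.

\begin{prop}\label{prop:mixing}
There is a random copy $c$ of $W$ in $L$ such that for every unitary representation $(\Sigma,\cH)$ of $L$:
\begin{enumerate}
\item $\gap(\Sigma^c)\geq\frac12\min\{1,\gap(\Sigma)\}$ and $\gap(\kappa^c)\geq\frac12$;
\item if neither $1$ nor $-1$ is an eigenvalue of $\Sigma(\theta)$, then $\Sigma^c$ is mixing.
\end{enumerate}
\end{prop}

The construction uses the following result.

\begin{thm}[{Lyons--Nazarov \cite[Thm 2.4]{LN}}]\label{thm:LN}
Every bipartite non-amenable simple Cayley graph $G$ has a perfect matching that is an $\Aut(G)$-equivariant factor of independent uniform labels on its vertices.
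\end{thm}

We also need the following lemma on the non-backtracking walk. Define an operator $N$ on $\cH^S$ by
\[(N\phi)(s):=\frac1{d-1}\sum_{s'\neq s^{-1}}\Sigma(s')\phi(s').\]

\begin{lem}\label{lem:nonbacktracking}
If neither $1$ nor $-1$ is an eigenvalue of $\Sigma(\theta)$, then $N^\ell\to0$ weakly.
\end{lem}
\begin{proof}
Let $P$ be the orthogonal projection onto the constant functions on $S$, and put $P^\perp:=I-P$. Let $J$ be the unitary $(J\phi)(s):=\Sigma(s^{-1})\phi(s^{-1})$. Then $N=\big(P-\frac1{d-1}P^\perp\big)J$. So for $\phi_\ell:=N^\ell\phi$ we have
\[\|\phi_\ell\|^2-\|\phi_{\ell+1}\|^2=\big(1-(d-1)^{-2}\big)\|P^\perp J\phi_\ell\|^2,\qquad P^\perp\phi_{\ell+1}=-\tfrac1{d-1}P^\perp J\phi_\ell.\]
Hence $P^\perp J\phi_\ell\to0$ and $P^\perp\phi_\ell\to0$.

If $\phi_\infty$ is a weak limit point of $(\phi_\ell)$, then both $\phi_\infty$ and $J\phi_\infty$ are constant. Call their values $v$ and $v'$. For every $s\in S$ we have $\Sigma(s)v=v'$, and so also $\Sigma(s)v'=v$. Thus $\Sigma(\theta)(v\pm v')=\pm(v\pm v')$, which forces $v=0$.
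\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mixing}]
Let $G$ be the Cayley tree of $L$, with edges $\{u,us\}$. Its automorphisms act on $X_L=[0,1]^L$ by $(\gamma x)(u)=x(\gamma^{-1}u)$. Split each label into $d-2$ independent labels. Apply Theorem \ref{thm:LN} to $G$, remove the resulting matching, and apply the theorem to the remaining trees with fresh labels. We can continue as long as the degree is at least $3$. This produces $d-2$ disjoint perfect matchings of $G$ that depend $\Aut(G)$-equivariantly on $x$.

For a reduced word $w=s_{i_n}\cdots s_{i_1}$ in $W$, let $u_w(x)\in L$ be the vertex reached from $e$ by following the matchings $i_1,\dots,i_n$ in this order. Put
\[w\cdot x:=u_w(x)^{-1}x.\]
This defines an action of $W$. It is free, because $|u_w(x)|=n$. If $\gamma\in\Aut(G)$ fixes $e$, then $u_w(\gamma x)=\gamma u_w(x)$. In particular $u_w$ is uniformly distributed on the sphere $S_n$ of radius $n$.

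For (1), apply Lemma \ref{lem:poincare} to the group $L$, with $Y=X_L$ and with $\cG$ the set of pairs $(x,g)$ such that $gx=s_i\cdot x$ for some $i$. Both deficiencies in the lemma equal $2/d\leq\eps$. If $v$ is the mean of $\xi$, the lemma gives
\[\frac1d\sum_{i=1}^{d-2}\|\Sigma^c(s_i)\xi-\xi\|^2\geq\|\xi-v\|^2+\gap(\Sigma)\|v\|^2.\]
This implies the first bound. Taking $\Sigma$ trivial and $v=0$ gives the second.

For (2), it is enough to consider $\xi=f\otimes v$ and $\eta=f'\otimes v'$, where $|f|,|f'|\leq1$ and $f,f'$ depend only on the coordinates in the ball $B_R$ of some radius $R\geq1$ around $e$. Let $w$ have length $n>2R$. Then
\[\langle\Sigma^c(w)\xi,\eta\rangle=\sum_{u\in S_n}I_w(u)\,\langle v,\Sigma(u)v'\rangle,\qquad I_w(u):=\int_{\{u_w=u\}}f(x)\,\overline{f'(u^{-1}x)}\,d\nu(x),\]
and $|I_w(u)|\leq1/|S_n|$.

Write $u$ in reduced form as $pmq$ with $|p|=|q|=R$. We claim that $I_w(u)$ depends only on $p$ and $q$. Let $u'=pm'q$ be another such word in $S_n$. Consider the map that is the identity on $B_R$, is left multiplication by $u'u^{-1}$ on $uB_R$, and sends the geodesic $[e,u]$ to $[e,u']$. It is an isomorphism between finite subtrees, so it extends to some $\gamma\in\Aut(G)$. The measure-preserving map $x\mapsto\gamma x$ takes $\{u_w=u\}$ to $\{u_w=u'\}$. It satisfies $f(\gamma x)=f(x)$ and $f'(u'^{-1}\gamma x)=f'(u^{-1}x)$. This proves the claim.

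Put $\ell:=n-2R$. Grouping the terms by $p$ and $q$, we get
\[|\langle\Sigma^c(w)\xi,\eta\rangle|\leq\sum_{p,q\in S_R}\frac1{|S_n|}\Big|\sum_m\big\langle\Sigma(p)^{-1}v,\;\Sigma(m)\Sigma(q)v'\big\rangle\Big|,\]
where $m$ runs over the words of length $\ell$ for which $pmq$ is reduced. Let $s$ be the last letter of $p$ and let $s'$ be the first letter of $q$. Then $\sum_m\Sigma(ms')$ is $(d-1)^{\ell+1}$ times the $(s,s')$ entry of $N^{\ell+1}$. Since $(d-1)^{\ell+1}\leq|S_n|$, Lemma \ref{lem:nonbacktracking} shows that each of the finitely many summands tends to $0$ as $n\to\infty$. The bound depends on $w$ only through $n$, so $\Sigma^c$ is mixing.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{General strategy and a preliminary lemma}
We compose three random copies: of $L$ in $\Gamma$, of $W$ in $L$, and of $F_2$ in $W$. The first transfers the problem to a free group, the second gives mixing, and the third gives exponential decay. Each of them must preserve spectral gaps up to a constant factor. For the first, this follows from the next lemma. We keep the notation $L,W,\theta$ of Section \ref{sec:mixing}.

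\begin{lem}\label{lem:decaytogap}
If a representation $\sigma$ of $L$ decays at rate $b\in[0,1]$, then $\gap(\sigma)\geq b/2$.
\end{lem}
\begin{proof}
Let $(w_n)$ be the simple random walk on $L$. At each step $|w_n|$ increases by $1$ with conditional probability at least $1-1/d$, and otherwise it decreases by $1$. Hence
\[\bbE\,e^{-b|w_n|}\leq\varphi(b)^n,\qquad\varphi(b):=(1-1/d)e^{-b}+e^b/d.\]
The function $\varphi$ is convex, with $\varphi(0)=1$ and $\varphi(1)\leq\frac12$. So $\varphi(b)\leq1-b/2$. For a dense set of $\xi$ we therefore have $|\langle\sigma(\theta)^n\xi,\xi\rangle|\leq C_\xi(1-b/2)^n$ for all $n$. By the spectral theorem, $\|\sigma(\theta)\|\leq1-b/2$.
\end{proof}

\subsection{End of the proof}
Take the random free subgroup of $\Gamma$ given by Proposition \ref{prop:decay}. Restrict it to the subgroup freely generated by $\beta^j\alpha\beta^{-j}$, $0\leq j<d/2$. This is a random copy $c_1$ of $L$ in $\Gamma$. Word length in $F_2$ is at least word length in $L$, so the decay rates are preserved. By Lemma \ref{lem:decaytogap},
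\[\gap(\pi^{c_1})\gtrsim\gap(\pi),\qquad\gap(\kappa^{c_1})\gtrsim1.\]
An eigenvector of $\pi^{c_1}(\theta)$ with eigenvalue $\pm1$ is an eigenvector of every generator, and $\alpha$ is one of the generators. By Proposition \ref{prop:decay}(3), there is no such eigenvector when $\pi$ has no nonzero invariant vectors.

Next use Lemma \ref{lem:compose} to compose $c_1$ with the random copy of $W$ from Proposition \ref{prop:mixing}. Call the result $c_2$. The subregular summands $\tau,\tau_0$ introduced by the lemma have Markov operators of norm at most $\eps$. They therefore have gap at least $1-\eps$ and no eigenvalue $\pm1$. Proposition \ref{prop:mixing} now gives
\[\gap(\pi^{c_2})\gtrsim\gap(\pi),\qquad\gap(\kappa^{c_2})\gtrsim1.\]
It also shows that $\pi^{c_2}$ is mixing whenever $\pi$ has no nonzero invariant vectors.

Now compose $c_2$ with the random free subgroup $c'$ of $W$ given by Proposition \ref{prop:decay}. We obtain a random free subgroup $c_3$ of $\Gamma$ with
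\[\pi^{c_3}\cong(\pi^{c_2}\oplus\tau)^{c'},\qquad\kappa^{c_3}\cong(\kappa^{c_2}\oplus\tau_0)^{c'}\oplus\kappa^{c'}.\]
Here $\tau,\tau_0$ are subregular representations of the non-amenable group $W$, so they are mixing and have gap $\gtrsim1$. Lemma \ref{lem:inherit} shows that $c_3$ satisfies part (1) of Theorem \ref{thm:main}. Proposition \ref{prop:decay} shows that it satisfies parts (2) and (3) with an absolute constant $a'>0$ in place of $K$. For the norm bound in (2), we use that constant functions correspond to constant functions and that
\[\langle\pi^{c_3}(w)v,v'\rangle=\int\langle\pi(c_3(w,x))v,v'\rangle\,d\nu(x).\]

Finally, choose an integer $j\geq K/a'$ and restrict $c_3$ to $\langle\alpha^j,\beta^j\rangle\cong F_2$. This multiplies all decay rates by $j$ and preserves mixing. The last assertion of the theorem follows because decay at a rate above $\frac12\log3$ implies subregularity, and $K\geq1>\frac12\log3$. \qed

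\subsection{Proofs of the corollaries}
We will use the following observation. If $\pi$ has almost invariant vectors, then so does $\pi^c$ for every random free subgroup $c$, by dominated convergence applied to constant functions. In that case $\pi^c$ is not subregular.

\begin{proof}[Proof of Corollary \ref{cor:coamenable}]
Apply Theorem \ref{thm:main}(2) to $\pi=\ell^2(\Gamma/H)$ and the unit vector $\delta_{g^{-1}H}$, whose stabilizer is $H^g$. This gives \eqref{eq:return}. If $H$ is not co-amenable, take $K\geq1$ with $K(1-\rho(\Gamma/H))>\log3$. Then \eqref{eq:return} is summable over $w$, and the Borel--Cantelli lemma gives the required finiteness.

Conversely, suppose that all the sets in the statement are almost surely finite. Consider the free action
\[w(x,gH):=(w\cdot x,\,c(w,x)gH)\]
of $F_2$ on $X_\Gamma\times\Gamma/H$. Each of the countably many sets $X_\Gamma\times\{gH\}$ meets almost every orbit in a finite set, so the action has a measurable fundamental domain. Hence $\ell^2(\Gamma/H)^c$ is subregular. By the observation above, $H$ is not co-amenable.
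\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:actions}]
Let $F_2$ act by $w(x,z):=(w\cdot x,c(w,x)z)$. This action is free. Its Koopman representation on $L^2_0(X_\Gamma\times Z)$ is $\kappa^c\oplus\pi^c$, where $\pi$ is the representation of $\Gamma$ on $L^2_0(Z)$. Both summands are mixing by Theorem \ref{thm:main}. If $\gap(\pi)>0$, both are subregular once $K$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:T}]
If $\Gamma$ has property (T), then $\gap(\pi)$ is bounded away from $0$ over all $\pi$ without nonzero invariant vectors. So we may apply Theorem \ref{thm:main} with $K$ large. If $\Gamma$ does not have property (T), some such $\pi$ has almost invariant vectors, and then $\pi^c$ is never subregular.
\end{proof}

\begin{rmk}\label{rmk:subrelations}
Let $\Gamma\curvearrowright Z$ be a probability measure preserving action with orbit relation $\mathcal R$, and let $\mathcal S\subset\mathcal R$ be a subrelation. Let $\rho$ be the norm of the Markov operator of $\mu$ on $L^2(\mathcal R/\mathcal S)$. This is the essential supremum of the co-spectral radius of \cite{AFH}. Apply Theorem \ref{thm:main}(2) to the indicator function of $\{(z,[z]_{\mathcal S})\mid z\in Z\}$. It shows that for independent random $x$ and $z$, the probability that $c(w,x)z\in[z]_{\mathcal S}$ is at most $e^{-K(1-\rho)|w|}$.
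\end{rmk}

The last two examples show that Corollary \ref{cor:coamenable} needs both the randomness and the conjugates.

\begin{ex}\label{ex:Burnside}
Let $\Gamma=F_2$ and let $H$ be the kernel of the map onto a free Burnside group of large odd exponent. The quotient is non-amenable \cite{Adian}, so $H$ is not co-amenable. Every element of $\Gamma$ has a positive power in $H$. Hence $H$ meets every nontrivial subgroup of $\Gamma$ in an infinite set.
\end{ex}

\begin{ex}\label{ex:wreath}
Let $\Gamma=F_2\wr\bbZ$ and let $H$ be the direct sum of the copies of $F_2$ at the positive coordinates. This subgroup is co-amenable, as in the wreath product example of \cite{FvL}. The copy of $F_2$ at coordinate $0$ is a random free subgroup with a deterministic cocycle, and it meets $H$ trivially.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AFH} M. Ab\'ert, M. Fraczyk and B. Hayes, \emph{Co-spectral radius for countable equivalence relations}, arXiv:2205.06692.

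\bibitem{Adian} S. I. Adian, \emph{Random walks on free periodic groups}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1139--1149.

\bibitem{BLS} I. Benjamini, R. Lyons and O. Schramm, \emph{Percolation perturbations in potential theory and random walks}, in: Random walks and discrete potential theory, Cambridge Univ. Press, 1999, 56--84.

\bibitem{Bowen} L. Bowen, \emph{Finitary random interlacements and the Gaboriau--Lyons problem}, Geom. Funct. Anal. 29 (2019), 659--689.

\bibitem{BHI} L. Bowen, D. Hoff and A. Ioana, \emph{von Neumann's problem and extensions of non-amenable equivalence relations}, Groups Geom. Dyn. 12 (2018), 399--448.

\bibitem{CI} I. Chifan and A. Ioana, \emph{Ergodic subequivalence relations induced by a Bernoulli action}, Geom. Funct. Anal. 20 (2010), 53--67.

\bibitem{Cowling} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979, 132--178.

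\bibitem{Dixmier} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem{FvL} M. Fraczyk and W. van Limbeek, \emph{Co-spectral radius of intersections}, arXiv:2206.14251.

\bibitem{GL} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009), 533--540.

\bibitem{Hayes} B. Hayes, \emph{Coamenability and cospectral radius for orbit equivalence relations}, arXiv:2410.16480.

\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem{JKL} S. Jackson, A. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002), 1--80.

\bibitem{Kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{Kun} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, arXiv:1303.4982.

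\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge Univ. Press, 2017.

\bibitem{LM} A. Lubotzky and S. Mozes, \emph{Asymptotic properties of unitary representations of tree automorphisms}, in: Harmonic analysis and discrete potential theory, Plenum, 1992, 289--298.

\bibitem{LN} R. Lyons and F. Nazarov, \emph{Perfect matchings as IID factors on non-amenable groups}, European J. Combin. 32 (2011), 1115--1125.

\bibitem{Monod} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the International Congress of Mathematicians, Vol. II, Eur. Math. Soc., 2006, 1183--1211.

\bibitem{PSN} I. Pak and T. Smirnova-Nagnibeda, \emph{On non-uniqueness of percolation on nonamenable Cayley graphs}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 495--500.

\bibitem{Popa} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008), 981--1000.

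\end{thebibliography}

\end{document}
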